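\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Ass}[Thm]{Assumption}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\x}{\mathbf x}
\newcommand{\X}{\mathbf X}
\newcommand{\vv}{\mathbf v}
\newcommand{\one}{\mathbf 1}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\ep}{\varepsilon}
\newcommand{\J}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Absence of localization in crossed fields]{Absence of localization for random Hamiltonians with crossed magnetic and electric fields}
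\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a quantum particle in the plane in crossed constant magnetic and electric fields and in a stationary Gaussian or Poisson random potential. For all nonzero values of the two fields and for every strength of the disorder, we prove that the spectrum is almost surely purely absolutely continuous. Moreover, every state moves asymptotically with the drift velocity of the clean system, and its kinetic energy leaves every bounded interval in time mean. There is no stationary state of finite density.
\end{abstract}

\maketitle

\section{Introduction}

Consider a charged quantum particle in $\R^2$ subject to a constant magnetic field orthogonal to the plane, a constant electric field parallel to it, and a real potential $V$. If neither field vanishes, a choice of units, axes and gauge brings the Hamiltonian to the form
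\[
H=H_V=H_0+V(\x),\qquad H_0=Q+Ex,\qquad Q=(D_x+y)^2+D_y^2 ,
\]
where $\x=(x,y)$, $D=-i\partial$ and $E>0$. For $V=0$ the particle runs along a cyclotron circle whose centre moves with the \emph{drift velocity} $\vv=(0,E)$.

An old question, coming from the quantum Hall effect, is whether impurities can bind the particle against this drift (see \cite{HL}, \cite{GM}). Dimassi, Kawamoto and Petkov \cite{DKP} discuss the conjecture that they cannot. For regular potentials decaying at infinity one has the following results.

\medskip
(I) There are no eigenvalues if $E+\partial_xV>0$ \cite{DP1}, or if $E$ is large \cite{AK}.

\smallskip
(II) The number of eigenvalues is finite \cite{DP2}.

\smallskip
(III) There are no eigenvalues if the support of $V$ is narrow in the direction of $\vv$ \cite{DKP}.

\medskip
\noindent
Potential wells do produce resonances with very long lifetimes \cite{FK}, \cite{KY}.

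A quantum Hall sample is filled with impurities, so its potential is a stationary random field which does not decay. For $E=0$ such potentials lead to Anderson localization; see \cite{CH2}, \cite{W} for Landau Hamiltonians with alloy type disorder and \cite{FLM} for Gaussian disorder. The localized states are responsible for the plateaus of the Hall conductance \cite{BES}. For a disordered sample the question above splits into two problems.

\medskip
{\bf (A)} Does any point or singular continuous spectrum survive an electric field?

\smallskip
{\bf (B)} Can the disorder slow down the drift, and can the particle remain in low Landau levels?

\medskip
\noindent
We show that the answers are negative for two standard continuum models of disorder, without any condition on the size of the fields or of the potential.

\begin{Ass}\label{ass}
The random potential $V$ is of one of the following types.

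{\rm (G)} $V$ is a centred stationary Gaussian field whose covariance belongs to the Schwartz space $\cS(\R^2)$ and has a strictly positive Fourier transform.

{\rm (P)} $V(\x)=\sum_jq_ju(\x-\x_j)$. Here $\{\x_j\}$ is a Poisson process of constant intensity $\rho>0$, and the charges $q_j$ are independent marks with a common absolutely continuous law of compact support. The profile $u$ is positive, $\hat u$ has no real zeros, and $u$ extends holomorphically to a strip $|\im\x|<\delta$, where it is $O(|\x|^{-N})$ for every $N$.
\end{Ass}

Examples are the covariance $\sigma^2e^{-|\x|^2/\ell^2}$, the profile $e^{-|\x|^2/\ell^2}$, and the screened Coulomb potential $e^{-\kappa r}/r$, $r=(|\x|^2+d^2)^{1/2}$, of a donor at distance $d$ from the plane. All parameters are arbitrary positive numbers. Our main results are the following.

\begin{Thm}\label{T1}
Let $E>0$ and let $V$ satisfy Assumption $\ref{ass}$. Then, almost surely, the spectrum of $H$ is equal to $\R$ and is purely absolutely continuous. In particular, $H$ has no eigenvalues.
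\end{Thm}

\begin{Thm}\label{T2}
Under the same assumptions the following holds almost surely. For every $f\in L^2(\R^2)$ and all $\ep,L>0$,
\begin{gather}
\lim_{t\to\infty}\bigl\|\one(|\x-t\vv|\ge\ep t)\,e^{-itH}f\bigr\|=0,\label{drift}\\
\lim_{T\to\infty}\frac1T\int_0^T\bigl\|\one(Q\le L)\,e^{-itH}f\bigr\|^2dt=0.\label{heat}
\end{gather}
\end{Thm}

By \eqref{drift}, the disorder does not change the drift velocity of any state. Thus, if the limit $t\to\infty$ is taken at fixed $E>0$, the Hall current has its classical value, without plateaus (Remark \ref{hall}). Formula \eqref{heat} describes Joule heating. It is false for $V=0$ and true for arbitrarily weak disorder.

The obstacle in both theorems is that $\partial_xV$ is unbounded in both directions. The total potential $Ex+V$ has infinitely many wells which trap a classical particle. The commutator $E+\partial_xV$ behind (I) is therefore not positive, and its negative part is spread over the whole plane. This distinguishes our problem from that of edge states in a weak random potential \cite{FGW}. For random Stark operators on the line, see \cite{BCD}. There, for point impurities, localization does survive a weak field \cite{DSS}.

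The proof has three steps. First, a particle in a high Landau level averages the potential along a long arc, as in \cite{PRV}. We show that consequently $e^{iH}e^{-iH_0}-1$ belongs to the space $L^6$ associated with the trace per unit area. This gives a positive commutator of Putnam's type \cite{Pu}, up to an error of finite trace per unit area. By an argument going back to Carey--Pincus \cite{CP} and Voiculescu \cite{Vo}, the spectrum cannot be purely singular. Related mechanisms appear in \cite{ABJ}, \cite{BW}.

Second, if singular spectrum were also present, it would survive the insertion of a distant impurity. The Fermi golden rule and unique continuation exclude this. The last argument is in the spirit of Agmon, Herbst and Skibsted \cite{AHS}. The conclusion is a continuum counterpart of the theorem of Jak\v si\'c and Last \cite{JL} for rank one perturbations; see also \cite{SS}.

Third, a stationary state of finite density commutes with all the scattering operators produced by inserting one impurity. These act irreducibly at almost every energy, and we deduce that no such state exists. Theorem \ref{T2} then follows from an ergodic theorem.

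We obtain no rate in \eqref{heat}. The second and third steps use the randomness in an essential way. They do not apply to a fixed potential, or to impurities fixed on a lattice.

Section 2 collects the tools. The propagator is estimated in Section 3, and the commutator estimate is proved in Section 4. Theorem \ref{T1} is proved in Section 5, stationary states are excluded in Section 6, and Theorem \ref{T2} is proved in Section 7. The Appendix justifies the Heisenberg equations.

\section{Preliminaries}

The norm and the scalar product of $L^2(\R^2)$ are $\|\cdot\|$ and $(\cdot,\cdot)$, the latter being linear in the second argument. We write $\J{\cdot}=(1+|\cdot|^2)^{1/2}$, $\cS=\cS(\R^2)$, and $f^a=f(\cdot-a)$ for $a\in\R^2$.

In case (P) we subtract the constant $\EE V$, so that $V$ is always centred. The derivatives of $V$ have moments of all orders. By the Sobolev inequality on unit squares, so do the seminorms
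\begin{equation}\label{semi}
\sup_\x\J{\x}^{-1/2}|\partial^\gamma V(\x)|.
\end{equation}
Our probability space $\Omega$ is the set of real smooth functions for which all these seminorms are finite. The translations $V\mapsto V^a$ preserve the probability and are mixing. A \emph{cylinder function} is a bounded Lipschitz function of finitely many values of $V$. Such functions are dense in $L^2(\Omega)$.

\begin{Lem}\label{insert}
There exist a countable set $\cU\subset\cS$ of almost everywhere positive functions and an absolutely continuous, compactly supported probability measure $\mu$ on $\R$ with the following properties. For $u\in\cU$ and a unit square $D$, put $w=qu^a$, where $q$ has law $\mu$, $a$ is uniform in $D$, and $V,q,a$ are independent. Let $F$ be measurable on $\Omega$.

{\rm (a)} We have $\EE|F(V+w)|\le C_u(\EE|F(V)|^2)^{1/2}$, with $C_u$ independent of $D$. If $F$ is bounded, then $\EE|F(V+w)-F(V)|\to0$ as $D$ goes to infinity.

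{\rm (b)} If $F(V+w)=0$ almost surely for one $u$ and all $D$, then $F(V)=0$ almost surely.

{\rm (c)} Let $\J{\x}^{-6}g\in L^1(\R^2)$. If for every $u\in\cU$ the set $\{a:\int gu^a\,d\x=0\}$ has positive measure, then $g=0$.
\end{Lem}

\begin{proof}
In case (P) take $\cU=\{u\}$ and let $\mu$ be the law of the charges. The Mecke formula gives $\EE|F(V+w)|=\rho^{-1}\EE(n_D|F(V)|)$, where $n_D$ is the number of points in $D$.

In case (G) let $\mu$ be uniform on $[0,1]$. Take $\cU=\{u_1(n\,\cdot):n\ge1\}$, where $u_1\ge0$ and $0\ne\hat u_1\in C_0^\infty$. The functions $qu^a$ lie in the Cameron--Martin space of $V$, with norms bounded in $q$ and $a$. Hence the law of $V+qu^a$ is equivalent to that of $V$, and its density is bounded in $L^2(\Omega)$ uniformly in $q$ and $a$.

In both cases we obtain (b) and the first part of (a). The second part of (a) is clear for cylinder functions, and it extends to all bounded $F$ by the first part. In (c) the function $a\mapsto\int gu^a$ is real analytic, so it vanishes identically. Thus $\hat g(k)\hat u(-k)=0$ for all $u\in\cU$, and the functions $\hat u$ have no common zero.
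\end{proof}

Introduce the guiding centre $\X=(X,Y)$ and the cyclotron vector $\zeta=\x-\X$ by
\[
X=x+D_y-E/2,\qquad Y=-D_x,\qquad\zeta=(E/2-D_y,\ D_x+y).
\]
Then $[Y,X]=[\zeta_1,\zeta_2]=i$, and $\X$ commutes with $\zeta$. A metaplectic transformation identifies $L^2(\R^2)$ with $L^2(\R)\otimes L^2(\R)$, with $\X$ acting on the first factor and $\zeta$ on the second. Let $e_n$ be the normalized eigenfunctions of $h=\zeta_1^2+\zeta_2^2$, with eigenvalues $2n+1$. We have
\begin{equation}\label{free}
H_0=h+EX+E^2/4,\qquad e^{itH_0}\X e^{-itH_0}=\X+t\vv,\qquad e^{itH_0}\zeta e^{-itH_0}=O_t\zeta,
\end{equation}
where $O_t$ is a rotation through the angle $2t$. The group $e^{itH_0}$ preserves $\cS$.

For $V\in\Omega$ the operator $H_V$ is essentially self-adjoint on $C_0^\infty$ \cite{IK}, and its domain contains $\cS$. The magnetic translations $T_a=e^{i(a_1Y-a_2X)}$ satisfy
\begin{equation}\label{cov}
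T_a\X T_a^*=\X-a,\qquad T_aH_VT_a^*=H_{V^a}-Ea_1 .
\end{equation}

Let $\cM$ be the von Neumann algebra of essentially bounded measurable families $A=(A_V)$ of operators which are \emph{covariant}, that is, $T_aA_VT_a^*=A_{V^a}$ almost surely for each $a$. The trace per unit area of $A\ge0$ is $\tau(A)=\EE\Tr(\one_DA\one_D)$, where $D$ is a unit square. It is a faithful normal semifinite trace, and $\tau(1)=\infty$; see \cite{BES}, \cite{BGKS}.

The space $L^p(\tau)$ consists of the closed operators affiliated with $\cM$ for which $\|A\|_p=\tau(|A|^p)^{1/p}$ is finite. Sums and products are taken in the algebra of $\tau$-measurable operators. The H\"older inequality and the usual duality hold \cite{PX}.

\begin{Lem}\label{mass}
Let $B_V\ge0$ be a measurable family of bounded operators such that $\widetilde B_V=\int T_aB_{V^{-a}}T_a^*\,da$ is uniformly bounded. Then $\widetilde B\in\cM$, and for $0\le N\in\cM$,
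\[
\EE\Tr(N^{1/2}BN^{1/2})=\tau(N^{1/2}\widetilde BN^{1/2}).
\]
\end{Lem}

\begin{proof}
Covariance follows by a change of variable. For $C\ge0$ we have $\Tr C=\int\Tr(\one_DT_aCT_a^*\one_D)\,da$. Take $C=N_V^{1/2}B_VN_V^{1/2}$, use the covariance of $N$, and replace $V$ by $V^{-a}$ under the expectation.
\end{proof}

For a unit vector $g\in L^2(\R)$, Moyal's identity reads $\int T_a(|g\rangle\langle g|\otimes1)T_a^*\,da=2\pi$. It also gives $\int|T_af\rangle\langle T_af|\,da\le2\pi\|f\|^2$ for $f\in L^2(\R^2)$. Take $g\in\cS(\R)$ and put $\varphi_n=g\otimes e_n\in\cS$. Lemma \ref{mass} yields
\begin{equation}\label{tr}
2\pi\,\tau(N)=\sum_n\EE(\varphi_n,N\varphi_n),\qquad\EE(f,Nf)\le2\pi\,\tau(N)\|f\|^2
\end{equation}
for nonrandom $f$. By monotone convergence these relations hold for all positive affiliated $N$. Taking $N=|A|^p$ and using Jensen's inequality, we get
\begin{equation}\label{vec}
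\EE\|Af\|^2\le2\pi\|A\|_p^2\|f\|^2,\qquad2\le p<\infty .
\end{equation}

Formula \eqref{tr} has three further consequences. Identities in $\cM+L^p(\tau)$, $p\ge2$, can be checked on $\cS$. The projections $\one(Q\le L)$ have finite trace. Finally, conjugation by $T_a$ or by $e^{itH_0}$ preserves $\tau$. Since
\[
W(t)=e^{itH}e^{-itH_0}
\]
belongs to $\cM$ by \eqref{cov}, the maps $\alpha_t(A)=e^{itH}Ae^{-itH}$ are trace preserving automorphisms of $\cM$.

We turn to the resolvent. Put $\Lambda=\J{\x}^{-3}$ and $\cH_\pm=\Lambda^{\pm1}L^2(\R^2)$. The modulus of the kernel of $(Q-i)^{-1}$ is a square integrable, exponentially decreasing function of $\x-\x'$. Hence $\J{\x}(Q-i)^{-1}\Lambda$ is Hilbert--Schmidt, and so is
\[
(H-i)^{-1}\Lambda=(Q-i)^{-1}\Lambda-(H-i)^{-1}(Ex+V)(Q-i)^{-1}\Lambda .
\]
By the Birman--Entina theorem \cite[Chapter 6]{Y}, for almost every $\lambda\in\R$ the limit
\[
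R=\lim_{\ep\downarrow0}(H-\lambda-i\ep)^{-1}:\cH_+\to\cH_-
\]
exists in norm and is compact. We call such $\lambda$ \emph{regular}. The operator $\Gamma=(R-R^*)/2i$ is nonnegative, and $\Gamma/\pi$ is almost everywhere the density of the spectral measure of $H$. In the sense of distributions,
\[
(H-\lambda)R=(H-\lambda)R^*=1,\qquad(H-\lambda)\Gamma=0 .
\]

Let $P\in\cM$ be a projection commuting with $H$. Denote by $\Sigma_P(V)$ the set where the measure $I\mapsto\Tr(\Lambda P\one_I(H)\Lambda)$ has a finite positive derivative. It is an essential support of the absolutely continuous spectrum of $H$ on $\Ran P$.

\begin{Lem}\label{zeroone}
Either $\Sigma_P$ is almost surely a null set, or its complement is almost surely a null set.
\end{Lem}

\begin{proof}
By \eqref{cov}, $\Sigma_P(V^a)=\Sigma_P(V)+Ea_1$ up to a null set. The translations with $a_1=0$ are ergodic, so $|\Sigma_P\cap I|$ is nonrandom for each interval $I$. The other translations show that it equals $c|I|$ for a constant $c$. By the Lebesgue density theorem, $c=0$ or $c=1$.
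\end{proof}

\section{Estimates of the propagator}

For a function $F$ on $\R^2$ write $F(t)=e^{itH_0}Fe^{-itH_0}$. If $F$ is a derivative of $V$, of any order, then $F(t)$ maps $\cS$ into itself.

\begin{Lem}\label{moment}
Let $V_1,\dots,V_m$ be derivatives of $V$ and let $0\le t\le1$. Let $A=A_1\cdots A_m$, where each $A_j$ is either $V_j(t)$ or $\int_0^tV_j(s)\,ds$. If at least five factors are of the second kind, then
\[
\Bigl|\sum_ne^{-\beta(2n+1)}\,\EE(\varphi_n,A\varphi_n)\Bigr|\le C
\]
with $C$ independent of $t$ and of $\beta>0$.
\end{Lem}

\begin{proof}
Let $v$ be the function with Fourier transform $\J{k}^{-4}$. It satisfies $0<v(\x)\le Ce^{-|\x|/2}$. For a partition $\mathcal P$ of $\{1,\dots,m\}$ into blocks with at least two elements, consider the finite positive measure
\[
d\nu_{\mathcal P}=\prod_{b\in\mathcal P}\delta\Bigl(\sum_{j\in b}k_j\Bigr)\prod_{j=1}^m\J{k_j}^{-4}dk_j .
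\]
In case (G) only the second cumulant of $V$ is nonzero. In case (P) the cumulant of order $l\ge2$ is $\rho\,\EE(q^l)\int\prod_{j\le l}u(\x_j-a)\,da$. Expanding moments in cumulants, we get in both cases
\[
\EE\prod_jV_j(\x_j)=\int e^{i\sum k_j\cdot\x_j}\,d\nu,\qquad|\nu|\le C\sum_{\mathcal P}\nu_{\mathcal P}.
\]
By \eqref{free} it follows that, as forms on $\cS$,
\[
\EE\,V_1(t_1)\cdots V_m(t_m)=\int\prod_{j=1}^m e^{ik_j\cdot(\X+t_j\vv+O_{t_j}\zeta)}\,d\nu .
\]
To justify this, multiply each $V_j$ by a cutoff $\vartheta(\x/L)$, use Fourier inversion and Fubini's theorem, and let $L\to\infty$. The moments of \eqref{semi} allow the passage to the limit.

On the support of $\nu$ we have $\sum k_j=0$. The last product is therefore a number of modulus one times $e^{i\xi\cdot\zeta}$, where $\xi=\sum O_{t_j}^{T}k_j$. By Mehler's formula,
\[
\sum_ne^{-\beta(2n+1)}(e_n,e^{i\xi\cdot\zeta}e_n)=\frac{e^{-|\xi|^2\coth(\beta)/4}}{2\sinh\beta}
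=\frac1{2\pi\cosh\beta}\int_{\R^2}e^{i\xi\cdot\eta-|\eta|^2\tanh\beta}\,d\eta .
\]
This quantity is positive, so we may replace $\nu$ by its majorant. Integrating in $k$ first, we obtain
\begin{equation}\label{classical}
\Bigl|\sum_ne^{-\beta(2n+1)}\EE\bigl(\varphi_n,V_1(t_1)\cdots V_m(t_m)\varphi_n\bigr)\Bigr|
\le C\sum_{\mathcal P}\int\prod_{b\in\mathcal P}\Bigl(\int\prod_{j\in b}v(O_{t_j}\eta-a)\,da\Bigr)d\eta .
\end{equation}

Now integrate over $[0,1]$ in the times belonging to factors of the second kind. The part of a circle lying in a disc of radius $r$ has length at most $2\pi r$. Hence
\[
\int_0^1v(O_s\eta-a)\,ds\le C\J{\eta}^{-1}\quad\text{uniformly in }a .
\]
In each block estimate one factor in $L^1(da)$, choosing it of the first kind if possible, and estimate the others in $L^\infty(da)$. Every block has at least two elements, so a block with $l$ factors of the second kind contributes $O(\J{\eta}^{-l/2})$. The integrand in $\eta$ is thus $O(\J{\eta}^{-5/2})$, which is integrable on $\R^2$.
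\end{proof}

Put $\cA=\bigcap_{6\le p<\infty}L^p(\tau)$. By H\"older's inequality, $\cA$ is an algebra and a bimodule over $\cM$. For operators we write $A^a=T_aAT_a^*$. We call $A\in\cA$ \emph{smooth} if $a\mapsto A^a$ is $C^\infty$ in every $L^p(\tau)$, $6\le p<\infty$.

\begin{Prop}\label{smooth}
The operator $W(1)-1$ is a smooth element of $\cA$.
\end{Prop}

\begin{proof}
For $0\le t\le1$ let $G(t)$ and $K(t)$ be the closures of the operators
\[
\int_0^tV(s)\,ds\qquad\text{and}\qquad V(t)\int_0^tV(s)\,ds
\]
defined on $\cS$. They are covariant. Let $A$ be one of them and let $p\ge6$ be even. Apply Lemma \ref{moment} to $(A^*A)^{p/2}$, let $\beta\to0$, and use \eqref{tr}. This gives $\|A\|_p\le C_p$.

Conjugation by $T_a$ replaces $V$ by $V^a$. On $\cS$, the derivatives of $A^a$ in $a$ are sums of operators of the same form, with $V$ replaced by its derivatives, and they obey the same bounds. By Taylor's formula, $G(t)$ and $K(t)$ are smooth, uniformly in $t$. Being symmetric and $\tau$-measurable, $G(t)$ is self-adjoint.

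On $\cS$ we have $W'(t)=iW(t)V(t)$. Hence $Z=W(1-iG)$ satisfies
\[
Z(t)=1+\int_0^tW(s)K(s)\,ds .
\]
The integrand is bounded in $L^p(\tau)$ and is continuous when applied to vectors of $\cS$. It is therefore weakly continuous, and the integral exists in $L^p(\tau)$. Thus $Z(t)\in1+\cA$ and
\[
Z'=ZM,\qquad M=(1-iG)^{-1}K,\qquad Z^{-1}=(1-iG)^{-1}W^*,\qquad\|Z^{-1}\|\le1 .
\]

If $S\in1+\cA$ has a bounded inverse, then $S^{-1}\in1+\cA$. The identity $(S^a)^{-1}-S^{-1}=(S^a)^{-1}(S-S^a)S^{-1}$ shows that $S^{-1}$ has as many derivatives in $a$ as $S$. In particular $(1-iG)^{-1}-1$ and $M$ are smooth, uniformly in $t$.

Differentiating $Z^aZ^{-1}$ in $t$, we find
\[
Z^a(t)-Z(t)=\int_0^tZ^a(s)\bigl(M^a(s)-M(s)\bigr)Z(s)^{-1}\,ds\ Z(t).
\]
Hence $Z^a$ is Lipschitz in $a$ in each $L^p(\tau)$, uniformly in $t$. The same formula then shows that it is differentiable, with
\[
\partial_aZ^a(t)=\int_0^tZ^a(s)\,\partial_aM^a(s)\,Z^a(s)^{-1}\,ds\ Z^a(t).
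\]
By induction $Z(t)-1$ is smooth. Since $W=Z(1-iG)^{-1}$, so is $W(t)-1$.
\end{proof}

\section{Mourre type estimate for the operator $H$}

In this section $W=W(1)$ and $\chi=\arctan$.

\begin{Lem}\label{comm}
For every $\eta>0$ there are $0\le N_j\in\cM$ with $\sum_j\tau(N_j)<\infty$ and with the following property. Let $f,f'\in L^2(\R^2)$, $g=(Y-i)^{-1}f$ and $g'=(Y-i)^{-1}f'$. Then, for every $V\in\Omega$,
\[
|(f,[\chi(Y),W]f')|\le\eta\bigl(\|g\|^2+\|g'\|^2\bigr)+\sum_j\bigl((g,N_jg)+(g',N_jg')\bigr).
\]
\end{Lem}

\begin{proof}
For $y,y'\in\R$ put $d=y-y'$ and $z=y'+sd$. Then
\[
(y+i)\bigl(\chi(y)-\chi(y')\bigr)(y'-i)=d\int_0^1\Bigl(1+\frac{(1-s)d}{z+i}\Bigr)\Bigl(1-\frac{sd}{z-i}\Bigr)ds .
\]
The functions $(z\pm i)^{-1}$ are Fourier transforms of integrable functions. So the right side equals $\sum_{k=1}^3d^k\int e^{i(\sigma y+\sigma'y')}dm_k(\sigma,\sigma')$ for some finite complex measures $m_k$. If $A$ and its iterated commutators $\ad_Y^kA$, $k\le3$, are bounded, it follows that
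\begin{equation}\label{doi}
(f,[\chi(Y),A]f')=\sum_{k=1}^3\int\bigl(e^{-i\sigma Y}g,(\ad_Y^kA)\,e^{i\sigma'Y}g'\bigr)\,dm_k .
\end{equation}
Indeed, it suffices to consider $f,f'$ in a bounded spectral subspace of $Y$. There \eqref{doi} is an identity between kernels if $A$ is Hilbert--Schmidt, and it extends to all $A$ by strong approximation.

Choose $\vartheta\in C_0^\infty(\R)$ with integral one, and set $\kappa_{-1}=0$ and
\[
\kappa_j=\int2^j\vartheta(2^js)\,e^{isY}(W-1)e^{-isY}ds,\qquad C_{jk}=\ad_Y^k(\kappa_j-\kappa_{j-1}),\qquad j\ge0 .
\]
The operators $C_{jk}$ belong to $\cM$, and $\kappa_j\to W-1$ strongly. Since $e^{isY}=T_{(s,0)}$, Proposition \ref{smooth} gives $\|C_{jk}\|_6\le C2^{-j}$.

For any bounded $C$ and any $\delta>0$ we have
\[
2|(\phi,C\phi')|\le(\phi,|C^*|\phi)+(\phi',|C|\phi'),\qquad|C|\le\delta+\delta^{-5}|C|^6 .
\]
Apply \eqref{doi} to $\kappa_j-\kappa_{j-1}$, use these inequalities with $\delta=\delta_02^{-j}$, and sum over $j$. For small $\delta_0$ we obtain the required estimate with
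\[
N_j=\delta_0^{-5}2^{5j}\sum_{k=1}^3\int\Bigl(e^{i\sigma Y}|C_{jk}^*|^6e^{-i\sigma Y}+e^{-i\sigma'Y}|C_{jk}|^6e^{i\sigma'Y}\Bigr)d|m_k| .
\]
Finally, $\tau(N_j)\le C\delta_0^{-5}2^{-j}$.
\end{proof}

The next lemma is classical \cite{CP}, \cite{Vo}.

\begin{Lem}\label{sing}
Let $U$ be a unitary operator with purely singular spectrum in a separable Hilbert space. There are finite rank orthogonal projections $\Pi_n$ such that $\Pi_n\to1$ strongly and $[U,\Pi_n]\to0$ in trace norm.
\end{Lem}

\begin{proof}
By a diagonal argument it suffices to treat a cyclic subspace, that is, multiplication by $z$ in $L^2(m)$, where $m$ is singular on the circle. Choose finitely many disjoint arcs of total length less than $1/n$ whose complement has $m$-measure less than $1/n$. Let $\Pi_n$ project onto the span of their indicator functions. The trace norm of $[U,\Pi_n]$ is at most $2/n$, and $\Pi_nf\to f$ for continuous $f$.
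\end{proof}

\begin{Prop}\label{ac}
Almost surely, $\Gamma\ne0$ for almost every $\lambda\in\R$.
\end{Prop}

\begin{proof}
Suppose not. By Lemma \ref{zeroone} with $P=1$, the spectrum of $H$ is then almost surely purely singular.

Put $U=e^{-iH}$. By \eqref{free}, $U^*(Y-E)U=WYW^*$. Therefore
\[
U^*\chi(Y-E)U-\chi(Y-E)=\chi(Y)-\chi(Y-E)-[\chi(Y),W]W^* .
\]
Since $E>0$, there is $c>0$ such that $\chi(y)-\chi(y-E)\ge2c\J{y}^{-2}$. Choose $\eta>0$ with $\eta(\J{y}^{-2}+\J{y-E}^{-2})\le c\J{y}^{-2}$, and set
\[
B=\chi(Y-E)+\eta\J{Y-E}^{-2}.
\]
Apply Lemma \ref{comm} with $f'=W^*f$. Then $\|g'\|^2=(f,U^*\J{Y-E}^{-2}Uf)$, and we obtain
\begin{equation}\label{mourre}
(f,(U^*BU-B)f)\ge c\|g\|^2-\sum_j\bigl((g,N_jg)+(g',N_jg')\bigr).
\end{equation}

Let $I=[0,1]$ and apply Lemma \ref{sing} to $U$ on $\Ran\one_I(H)$. Sum \eqref{mourre} over an orthonormal basis of $\Ran\Pi_n$. The left side becomes $\Tr((U\Pi_nU^*-\Pi_n)B)$, which tends to zero. By Fatou's lemma,
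\begin{equation}\label{traces}
c\Tr B_0\le\sum_j\Tr\bigl(N_j^{1/2}(B_0+B_1)N_j^{1/2}\bigr),
\end{equation}
where
\[
B_0=(Y-i)^{-1}\one_I(H)(Y+i)^{-1},\qquad B_1=(Y-i)^{-1}W^*\one_I(H)W(Y+i)^{-1}.
\]
In the notation of Lemma \ref{mass}, formula \eqref{cov} gives
\[
\widetilde B_0=\iint(Y-a_2-i)^{-1}\one_I(H-Ea_1)(Y-a_2+i)^{-1}\,da_1\,da_2=\frac\pi E .
\]
As $W$ is covariant and unitary, also $\widetilde B_1=\pi/E$. Taking expectations in \eqref{traces}, we get $c\,\tau(1)\le2\sum_j\tau(N_j)<\infty$. This contradicts $\tau(1)=\infty$.
\end{proof}

\section{Absence of eigenvalues and of singular continuous spectrum}

Fix a function $b\ge0$ such that $b^2$ is a translate of an element of $\cU$. We will insert an impurity in the square $D_k=[k,k+1]\times[0,1]$, which for large $k$ lies deep in the classically forbidden region.

\begin{Lem}\label{far}
Let $V\in\Omega$, let $\lambda$ be regular, and let $u\in\cU$. Put $c=(u^a)^{1/2}$. Then the norms of $cRc$, $cRb$ and $bRc$ in $L^2(\R^2)$ are $O(k^{-1})$ as $k\to\infty$, uniformly for $a\in D_k$.
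\end{Lem}

\begin{proof}
By \eqref{semi}, for large $k$ we have $Ex+V-\lambda\ge Ek/4$ in the disc $|\x-a|\le k/2$. Let $f\in\cH_+$ and $\psi=Rf$. If $0\le\vartheta\le1$ is smooth and supported in this disc, integration by parts in $(\vartheta^2\psi,(H-\lambda)\psi)$ gives
\[
\tfrac14Ek\|\vartheta\psi\|^2\le\|f\|\,\|\vartheta\psi\|+\||\nabla\vartheta|\psi\|^2 .
\]
Iterate this with five nested cutoffs, each equal to one for $|\x-a|\le k/4$ and with gradient $O(k^{-1})$. The $L^2$ norm of $\psi$ on the larger disc is at most $Ck^3\|f\|_{\cH_+}$, and each step gains a factor $k^{-3/2}$. Outside the smaller disc, $c\J{\x}^3=O(k^{-\infty})$. Hence
\[
\|cRf\|\le Ck^{-1}\|f\|+Ck^{-4}\|f\|_{\cH_+}.
\]
The same holds for $R^*$. As maps from $L^2$ to $\cH_+$, $b$ is bounded and $c$ has norm $O(k^3)$. The lemma follows.
\end{proof}

\begin{Prop}\label{noreal}
For almost every $(V,\lambda)$, the operator $A=bRb$ has no nonzero real eigenvalue.
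\end{Prop}

\begin{proof}
By Proposition \ref{ac} and Fubini's theorem, we may fix $\lambda$ such that almost surely $\lambda$ is regular and $\Gamma\neq0$. The operator $A$ is compact and $\im A=b\Gamma b\ge0$. If $Af=\nu f$ with $\nu$ real, then $(bf,\Gamma bf)=0$, and therefore
\begin{equation}\label{silent}
\Gamma bf=0,\qquad A^*f=\nu f .
\end{equation}
In particular, the nonzero real eigenvalues are semisimple.

\emph{Step 1. A real eigenvalue survives the insertion of an impurity.}
Let $J$ be an open disc with rational real centre and rational radius, such that $0\notin\overline J$. Let $n_J(V)$ be the total multiplicity of the real eigenvalues of $A$ in $J$, with $n_J(V)=0$ if $\lambda$ is not regular. Apply Lemma \ref{insert}(a) to the indicator functions of the sets $\{n_J=m\}$. By Fatou's lemma, almost every $V$ has the following property. For each $J$ and each $u\in\cU$ there are arbitrarily large $k$ such that
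\begin{equation}\label{persist}
n_J(V+qu^a)=n_J(V)
\end{equation}
for a set of $(q,a)\in\R\times D_k$ of positive measure $d\mu\,da$.

Fix such a $V$, and suppose that $Af=\nu f$ with $f\ne0$ and $\nu\in\R\setminus\{0\}$. Choose $J\ni\nu$ so that $\overline J$ contains no other point of the spectrum of $A$. Let $\Pi$ be the Riesz projection at $\nu$ and let $S=(A-\nu)^{-1}(1-\Pi)$ be the reduced resolvent. Choose $\phi=\Gamma g\ne0$ with $g\in\cH_+$, and put
\[
\psi=Rbf,\qquad\phi_1=\phi-R^*bS^*b\phi .
\]
These functions belong to $\cH_-$ and do not depend on $u$ or $a$.

\emph{Step 2. The golden rule.}
Let $u\in\cU$ and $a\in D_k$, with $k$ large and as in \eqref{persist}, and put $c=(u^a)^{1/2}$. Fix a complex disc containing $0$ and the support of $\mu$. By Lemma \ref{far}, for $q$ in this disc the operators
\[
L_q=(1+qu^aR)^{-1}=1-qc(1+qcRc)^{-1}cR
\]
exist on $\cH_+$ and are holomorphic in $q$, and $A_q=bRL_qb=A+O(k^{-2})$. The Riesz projection $\Pi_q$ of $A_q$ for $J$ is thus holomorphic and has rank $n_J(V)$.

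For real $q$, the point $\lambda$ is regular for $V+qu^a$. The boundary value of the resolvent is $RL_q$, and its imaginary part is $L_q^*\Gamma L_q$. If \eqref{persist} holds, then $\Ran\Pi_q$ is spanned by eigenvectors with real eigenvalues, and \eqref{silent} gives
\begin{equation}\label{ident}
\Gamma L_qb\,\Pi_q=0 .
\end{equation}
For $a$ in a set of positive measure, \eqref{persist} holds for uncountably many $q$. For these $a$, the identity \eqref{ident} holds in the whole disc, by analyticity.

Apply \eqref{ident} to $f$ and differentiate at $q=0$. We have $\dot L=-u^aR$ and $\dot A=-bRu^aRb$. Since $\nu$ is semisimple, $\dot\Pi f=-S\dot Af=SbRu^a\psi$. We obtain $\Gamma(1-bSbR)u^a\psi=0$. Pairing with $g$ gives
\[
\int\overline{\phi_1}\,\psi\,u^a\,d\x=0 .
\]
By Lemma \ref{insert}(c), $\overline{\phi_1}\psi=0$.

\emph{Step 3. Unique continuation.}
Since $b\psi=\nu f$, the function $\psi$ is a nonzero solution of $(H-\lambda-\nu^{-1}b^2)\psi=0$. This elliptic equation has smooth coefficients, so $\psi\neq0$ on a dense open set. The function $\phi_1$ is locally in $H^2$, hence continuous, and it follows that $\phi_1=0$. But then $bS^*b\phi=-(H-\lambda)\phi_1=0$, so $\phi=\phi_1=0$. This is a contradiction.
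\end{proof}

\begin{proof}[Proof of Theorem $\ref{T1}$]
For almost every $V$ there is a Lebesgue null set $\mathcal N$ such that every $\lambda\notin\mathcal N$ is regular and $1+q\,bRb$ is invertible for all real $q$. Write $A(z)=b(H-z)^{-1}b$. Then
\[
b(H+qb^2-z)^{-1}b=(1+qA(z))^{-1}A(z)
\]
has a finite limit as $z\to\lambda+i0$, for every $\lambda\notin\mathcal N$. The range of $b$ is dense. By the theorem of de la Vall\'ee Poussin, the singular part of $H+qb^2$ is carried by $\mathcal N$.

The set $\mathcal N$ does not depend on $q$. Spectral averaging \cite[Section 4]{CH1} states that, for a fixed null set $\mathcal N$, one has $b\,\one_{\mathcal N}(H+qb^2)\,b=0$ for almost every $q$. Hence $H+qb^2$ is purely absolutely continuous for almost every $(V,q)$.

This holds with $b^2=u^a$ for every $a$. By Lemma \ref{insert}(b), $H$ is almost surely purely absolutely continuous. Its spectrum is $\R$ by Proposition \ref{ac}.
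\end{proof}

\section{Absence of stationary states}

A homogeneous state of independent fermions is an operator $\varrho\in\cM$ with $0\le\varrho\le1$. Its density is $\tau(\varrho)$, and it is stationary if it commutes with $H$. The next result, applied to the spectral projections of $\varrho$, shows that a stationary state of finite density is zero.

\begin{Prop}\label{nostat}
If a projection $P\in\cM$ commutes with $H$ and $\tau(P)<\infty$, then $P=0$.
\end{Prop}

\begin{proof}
\emph{Step 1. Approximation by local operators.}
Let $F\ge0$ be a cylinder function, let $f\in\Ran\one(Q\le L)$, and put
\[
A_V=\int F(V^{-a})\,|T_af\rangle\langle T_af|\,da .
\]
Then $A\in\cM$ and $0\le A\le C\one(Q\le L)$, so $A\in L^2(\tau)$. For real $w\in\cS$ the operator $A_{V+w}-A_V$ is of trace class, because $F(V^{-a}+w^{-a})-F(V^{-a})$ is integrable in $a$.

By Lemma \ref{mass} and \eqref{vec}, we have $\tau(AN)=\EE[F\,(f,Nf)]$ for $N\in L^2(\tau)$. If this vanishes for all $F$, $f$ and $L$, then $N=0$. Hence $P$ is a limit in $L^2(\tau)$ of real linear combinations of such operators.

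\emph{Step 2. The projection commutes with the scattering operators.}
Let $w=qu^a$ be as in Lemma \ref{insert} and put $H'=H+w$. Almost surely $H$ and $H'$ are both purely absolutely continuous, and the difference of their resolvents is of trace class. By the Kuroda--Birman theorem, the wave operators $\cW_\pm=\text{s-}\lim_{t\to\pm\infty}e^{itH'}e^{-itH}$ exist and are unitary. For nonrandom unit vectors $f,f'$,
\[
\bigl(f',(P_{V+w}\cW_\pm-\cW_\pm P_V)f\bigr)=\lim_{t\to\pm\infty}\bigl(e^{-itH'}f',(P_{V+w}-P_V)e^{-itH}f\bigr).
\]
Replace $P$ on the right by one of the combinations $A$ from Step 1. The limit becomes zero, since $A_{V+w}-A_V$ is compact and $e^{-itH}f\to0$ weakly. The error of this replacement is at most
\[
\|(\alpha_t(P-A))_{V+w}f'\|+\|(\alpha_t(P-A))_Vf\| .
\]
By Lemma \ref{insert}(a) and \eqref{vec}, its expectation is at most $C\|P-A\|_2$, uniformly in $t$. Fatou's lemma now gives $P_{V+w}\cW_\pm=\cW_\pm P_V$ almost surely.

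Thus, for almost every $V$, the projection $P_V$ commutes with $\cW_+^*\cW_-$ for all $u\in\cU$ and for $d\mu\,da$-almost all $(q,a)$. Fix such a $V$. For each $u$ choose a countable dense set of points $a$, and for each of them an infinite bounded set of charges $q$, countable as well, for which this commutation holds.

\emph{Step 3. Irreducibility.}
We use the stationary form of trace class scattering theory \cite[Chapters 5--7]{Y}. Decompose $H$ in a direct integral $\int^\oplus\mathfrak h(\lambda)\,d\lambda$. For almost every $\lambda$, evaluation at $\lambda$ is a bounded operator $\cF(\lambda):\cH_+\to\mathfrak h(\lambda)$ with dense range, and $\pi\cF(\lambda)^*\cF(\lambda)=\Gamma$. The fibre of $\cW_+^*\cW_-$ is
\[
1-2\pi iq\,\cF(\lambda)c\,(1+qcRc)^{-1}c\,\cF(\lambda)^*,\qquad c=(u^a)^{1/2}.
\]
For almost every $\lambda$, the fibre $P(\lambda)$ of $P_V$ commutes with this operator for all the chosen $u,a,q$. The expression is meromorphic in $q\in\mathbb C$, so the commutator vanishes identically in $q$. The derivative at $q=0$ shows that $P(\lambda)$ commutes with $\cF(\lambda)u^a\cF(\lambda)^*$. By continuity this holds for all $a$.

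Suppose that there are nonzero vectors $\xi\in\Ran P(\lambda)$ and $\xi'\in\ker P(\lambda)$. The functions $\phi=\cF(\lambda)^*\xi$ and $\phi'=\cF(\lambda)^*\xi'$ are nonzero. They lie in the closure of $\Ran\Gamma$ in $\cH_-$, so they are annihilated by $H-\lambda$. Moreover, $\int\overline\phi\,\phi'u^a\,d\x=0$ for all $u$ and $a$. By Lemma \ref{insert}(c), $\overline\phi\,\phi'=0$, which contradicts unique continuation.

Therefore $P(\lambda)$ is $0$ or $1$ for almost every $\lambda$, that is, $P=\one_{\Sigma_P}(H)$. By Lemma \ref{zeroone} and Theorem \ref{T1}, either $P=0$ or $P=1$. The second case is impossible, since $\tau(1)=\infty$.
\end{proof}

\section{Drift and growth of the kinetic energy}

Put $M_n(A)=n^{-1}\sum_{k=0}^{n-1}\alpha_k(A)$. We use the maximal ergodic theorem of Junge and Xu \cite{JX} for a trace preserving automorphism. It states that for $1<p<\infty$ and $0\le A\in L^p(\tau)$ there is $A^\sharp\in L^p(\tau)$ such that $M_n(A)\le A^\sharp$ for all $n$ and $\|A^\sharp\|_p\le C_p\|A\|_p$.

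\begin{Lem}\label{erg}
Let $A\in L^p(\tau)$, $2\le p<\infty$, and let $f\in L^2(\R^2)$. Then $\|M_n(A)\|_p\to0$, and $(f,M_n(A)f)\to0$ almost surely.
\end{Lem}

\begin{proof}
We claim that the elements $\alpha_1(C)-C$, with $C\in\cM\cap L^p(\tau)$, are dense in $L^p(\tau)$. Otherwise the dual space contains a nonzero element fixed by $\alpha_1$. A suitable spectral projection $P'$ of its modulus is fixed by $\alpha_1$ and satisfies $0<\tau(P')<\infty$. Then $\int_0^1\alpha_t(P')\,dt$ is a stationary state of density $\tau(P')$, contrary to Proposition \ref{nostat}.

Both assertions are obvious on this dense set. The first extends to $L^p(\tau)$ because the maps $M_n$ are contractions. For the second, write $A$ as a linear combination of four positive elements. The maximal theorem and \eqref{vec} give
\[
\EE\sup_n|(f,M_n(A)f)|\le C\|A\|_p\|f\|^2 ,
\]
so the second assertion extends as well.
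\end{proof}

\begin{proof}[Proof of Theorem $\ref{T2}$]
By density, it suffices to prove \eqref{drift} and \eqref{heat} almost surely for each fixed $f\in\cS$ with $\|f\|=1$. Formula \eqref{heat} follows from Lemma \ref{erg} applied to $\int_0^1\alpha_t(\one(Q\le L))\,dt\in L^2(\tau)$.

Put $\psi(t)=e^{-itH}f$ and $\X(t)=e^{itH}\X e^{-itH}$. By Proposition \ref{smooth}, the limit
\[
\Phi=\lim_{s\to0}\frac1{is}\bigl(We^{isY}W^*e^{-isY}-1\bigr),\qquad W=W(1),
\]
exists in $L^6(\tau)$. The automorphism $\alpha_k$ maps the expression under the limit to
\[
\frac1{is}\bigl(e^{is(Y(k+1)-E)}e^{-isY(k)}-1\bigr).
\]
By Lemma \ref{heis}, $f$ lies in the domains of $Y(k)$ and $Y(k+1)$. Using \eqref{vec}, we conclude that almost surely $\alpha_k(\Phi)f=(Y(k+1)-Y(k)-E)f$. Since $\Phi^*\Phi\in L^3(\tau)$, Lemma \ref{erg} gives
\[
n^{-2}\|(Y(n)-Y-nE)f\|^2\le\frac1n\sum_{k=0}^{n-1}\|\alpha_k(\Phi)f\|^2=(f,M_n(\Phi^*\Phi)f)\to0
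\]
almost surely. The same argument applies to $X$, with $E$ replaced by $0$. Hence
\begin{equation}\label{integer}
\|(\X(n)-n\vv)f\|=o(n).
\end{equation}

It remains to pass to real times and from $\X$ to $\x$. Put $r(t)=1+\|\X\psi(t)\|$. Conservation of energy reads
\[
\|\zeta\psi(t)\|^2+(\psi(t),(EX+V+E^2/4)\psi(t))=(f,Hf).
\]
Since $|V|\le C\J{\x}^{1/2}$ and $\x=\X+\zeta$, it implies $\|\zeta\psi(t)\|\le Cr(t)^{1/2}$. By \eqref{semi}, also $\|(\nabla V)\psi(t)\|\le Cr(t)^{1/2}$. Lemma \ref{heis} now gives
\[
\|(\X(t)-\X(n))f\|\le C\int_n^tr(s)^{1/2}ds,\qquad n\le t\le n+1 .
\]
By Gronwall's inequality and \eqref{integer}, $r(t)\le Cr(n)=O(n)$ on this interval. Thus both $\|(\X(t)-\X(n))f\|$ and $\|\zeta\psi(t)\|$ are $O(n^{1/2})$. We obtain $\|(\x-t\vv)\psi(t)\|=o(t)$, and \eqref{drift} follows from Chebyshev's inequality.
\end{proof}

\begin{Rem}\label{hall}
{\rm Let $\varrho$ be any homogeneous state of finite density. By the proof above, the guiding centre current in the $y$ direction, averaged over the time interval $[0,n]$, is $E\tau(\varrho)+\tau(\varrho M_n(\Phi))$. Since $\varrho\in L^{6/5}(\tau)$, Lemma \ref{erg} shows that it converges to $E\tau(\varrho)$. Likewise, the current in the $x$ direction converges to zero. So for every $E>0$ the limiting Hall conductivity equals the density. The quantized values of linear response theory \cite{BES}, \cite{BGKS} arise when the limit $E\to0$ is taken first.}
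\end{Rem}

\appendix
\section{}

\begin{Lem}\label{heis}
Let $V\in\Omega$, $f\in\cS$ and $\psi(t)=e^{-itH}f$. Then $\|\X\psi(t)\|+\|\zeta\psi(t)\|$ is locally bounded in $t$, and
\[
\X(t)f=(\X+t\vv)f+\int_0^te^{isH}(\nabla^\perp V)\psi(s)\,ds,\qquad\nabla^\perp V=(-\partial_yV,\partial_xV).
\]
\end{Lem}

\begin{proof}
Let $V_L=\vartheta(\x/L)V$, where $L\ge1$ and $\vartheta\in C_0^\infty$ is real and equal to one near $0$. Put $H_L=H_0+V_L$. The Dyson series shows that $\psi_L(t)=e^{-itH_L}f$ is a smooth function of $t$ with values in $\cS$. On $\cS$ we have
\[
i[H_L,\X]=\vv+\nabla^\perp V_L,\qquad i[H_L,\zeta]=\dot O_0\zeta-\nabla^\perp V_L .
\]
This proves the formula for $V_L$. Since $|\nabla V_L|\le C\J{\x}^{1/2}$ uniformly in $L$, Gronwall's inequality bounds $\|\X\psi_L(t)\|+\|\zeta\psi_L(t)\|$ uniformly in $L$ and locally uniformly in $t$.

The operators $H_L$ converge to $H$ on the core $C_0^\infty$, so $e^{-itH_L}\to e^{-itH}$ strongly. The bounds pass to the limit, and $\X\psi_L(t)\to\X\psi(t)$ weakly. By interpolation, $\J{\x}^{1/2}\psi_L(t)\to\J{\x}^{1/2}\psi(t)$ in norm. We may therefore let $L\to\infty$ in the formula.
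\end{proof}

\begin{thebibliography}{BGKS}

\bibitem[AK]{AK} T. Adachi and M. Kawamoto, {\em Avron--Herbst type formula in crossed constant magnetic and time-dependent electric fields}, Lett. Math. Phys. {\bf 102} (2012), 65--90.

\bibitem[AHS]{AHS} S. Agmon, I. Herbst and E. Skibsted, {\em Perturbation of embedded eigenvalues in the generalized $N$-body problem}, Commun. Math. Phys. {\bf 122} (1989), 411--438.

\bibitem[ABJ]{ABJ} J. Asch, O. Bourget and A. Joye, {\em On stable quantum currents}, J. Math. Phys. {\bf 61} (2020), 092104.

\bibitem[BES]{BES} J. Bellissard, A. van Elst and H. Schulz-Baldes, {\em The noncommutative geometry of the quantum Hall effect}, J. Math. Phys. {\bf 35} (1994), 5373--5451.

\bibitem[BCD]{BCD} F. Bentosela, R. Carmona, P. Duclos, B. Simon, B. Souillard and R. Weder, {\em Schr\"odinger operators with an electric field and random or deterministic potentials}, Commun. Math. Phys. {\bf 88} (1983), 387--397.

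\bibitem[BW]{BW} A. Bols and A. H. Werner, {\em Absolutely continuous edge spectrum of Hall insulators on the lattice}, Ann. Henri Poincar\'e {\bf 23} (2022), 549--554.

\bibitem[BGKS]{BGKS} J.-M. Bouclet, F. Germinet, A. Klein and J. Schenker, {\em Linear response theory for magnetic Schr\"odinger operators in disordered media}, J. Funct. Anal. {\bf 226} (2005), 301--372.

\bibitem[CP]{CP} R. W. Carey and J. D. Pincus, {\em Unitary equivalence modulo the trace class for self-adjoint operators}, Amer. J. Math. {\bf 98} (1976), 481--514.

\bibitem[CH1]{CH1} J.-M. Combes and P. D. Hislop, {\em Localization for some continuous, random Hamiltonians in $d$-dimensions}, J. Funct. Anal. {\bf 124} (1994), 149--180.

\bibitem[CH2]{CH2} J.-M. Combes and P. D. Hislop, {\em Landau Hamiltonians with random potentials: localization and the density of states}, Commun. Math. Phys. {\bf 177} (1996), 603--629.

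\bibitem[DSS]{DSS} F. Delyon, B. Simon and B. Souillard, {\em From power pure point to continuous spectrum in disordered systems}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. {\bf 42} (1985), 283--309.

\bibitem[DKP]{DKP} M. Dimassi, M. Kawamoto and V. Petkov, {\em Absence of embedded eigenvalues for Hamiltonian with crossed magnetic and electric fields}, arXiv:2003.02000.

\bibitem[DP1]{DP1} M. Dimassi and V. Petkov, {\em Spectral shift function for operators with crossed magnetic and electric fields}, Rev. Math. Phys. {\bf 22} (2010), 355--380.

\bibitem[DP2]{DP2} M. Dimassi and V. Petkov, {\em Spectral problems for operators with crossed magnetic and electric fields}, J. Phys. A {\bf 43} (2010), 474015.

\bibitem[FK]{FK} C. Ferrari and H. Kova\v r\'\i k, {\em Resonance width in crossed electric and magnetic fields}, J. Phys. A {\bf 37} (2004), 7671--7697.

\bibitem[FLM]{FLM} W. Fischer, H. Leschke and P. M\"uller, {\em Spectral localization by Gaussian random potentials in multi-dimensional continuous space}, J. Stat. Phys. {\bf 101} (2000), 935--985.

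\bibitem[FGW]{FGW} J. Fr\"ohlich, G. M. Graf and J. Walcher, {\em On the extended nature of edge states of quantum Hall Hamiltonians}, Ann. Henri Poincar\'e {\bf 1} (2000), 405--442.

\bibitem[GM]{GM} S. Gyger and P. A. Martin, {\em Lifetimes of impurity states in crossed magnetic and electric fields}, J. Math. Phys. {\bf 40} (1999), 3275--3282.

\bibitem[HL]{HL} E. H. Hauge and J. M. J. van Leeuwen, {\em Bound states and metastability near a scatterer in crossed electromagnetic fields}, Physica A {\bf 268} (1999), 525--552.

\bibitem[IK]{IK} T. Ikebe and T. Kato, {\em Uniqueness of the self-adjoint extension of singular elliptic differential operators}, Arch. Rational Mech. Anal. {\bf 9} (1962), 77--92.

\bibitem[JL]{JL} V. Jak\v si\'c and Y. Last, {\em Spectral structure of Anderson type Hamiltonians}, Invent. Math. {\bf 141} (2000), 561--577.

\bibitem[JX]{JX} M. Junge and Q. Xu, {\em Noncommutative maximal ergodic theorems}, J. Amer. Math. Soc. {\bf 20} (2007), 385--439.

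\bibitem[KY]{KY} K. Kameoka and N. Yoshida, {\em Semiclassical shape resonances for magnetic Stark Hamiltonians}, arXiv:2603.27196.

\bibitem[PX]{PX} G. Pisier and Q. Xu, {\em Non-commutative $L^p$-spaces}, Handbook of the Geometry of Banach Spaces, Vol. 2, North-Holland, 2003, 1459--1517.

\bibitem[PRV]{PRV} A. Pushnitski, G. Raikov and C. Villegas-Blas, {\em Asymptotic density of eigenvalue clusters for the perturbed Landau Hamiltonian}, Commun. Math. Phys. {\bf 320} (2013), 425--453.

\bibitem[Pu]{Pu} C. R. Putnam, Commutation Properties of Hilbert Space Operators and Related Topics, Springer, 1967.

\bibitem[SS]{SS} C. Sadel and H. Schulz-Baldes, {\em Random Dirac operators with time reversal symmetry}, Commun. Math. Phys. {\bf 295} (2010), 209--242.

\bibitem[Vo]{Vo} D. Voiculescu, {\em Some results on norm-ideal perturbations of Hilbert space operators}, J. Operator Theory {\bf 2} (1979), 3--37.

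\bibitem[W]{W} W.-M. Wang, {\em Microlocalization, percolation, and Anderson localization for the magnetic Schr\"odinger operator with a random potential}, J. Funct. Anal. {\bf 146} (1997), 1--26.

\bibitem[Y]{Y} D. R. Yafaev, Mathematical Scattering Theory: General Theory, Amer. Math. Soc., 1992.

\end{thebibliography}
\end{document}
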